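# Transverse instability of the NLS line soliton leads to collapse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the line soliton of the focusing cubic Schrödinger equation on a sufficiently wide cylinder is unstable by finite-time blow-up. There is a smooth solution that converges to the soliton as $t\to-\infty$ and blows up in finite time, and the blow-up persists under $H^1$ perturbations. The proof has two parts of independent interest. First, solutions leaving the soliton approximately reach any positive analytic long-wave amplitude profile of the same mass. Second, we prove a virial criterion that needs no symmetry, decay or smallness of mass. It also shows that every negative-energy $H^1$ solution of the mass-critical NLS on $\mathbb R^d$ blows up in finite time.

## 1. Introduction

Consider
$$iu_t+\Delta u+|u|^2u=0,\qquad (x,y)\in\mathbb R\times\mathbb T_L,\quad \mathbb T_L=\mathbb R/2\pi L\mathbb Z.\tag{1}$$
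The line soliton is $e^{it}Q(x)$, where $Q=\sqrt2\,\mathrm{sech}$. We write $Q_\lambda(x)=\lambda Q(\lambda x)$. A solution *blows up in finite time* if its maximal $H^1$ existence time is finite, in which case $\|\nabla u(t)\|_2\to\infty$.

### Previous results

Zakharov and Rubenchik [ZR] found that the line soliton is linearly unstable. Rousset and Tzvetkov [RT1, RT2] proved nonlinear instability: for large $L$, arbitrarily small perturbations leave a fixed small neighbourhood of the soliton's orbit. The stability threshold is $L=1/\sqrt3$; see Yamazaki [Ya].

These theorems do not say what happens outside that neighbourhood. The physical expectation is that the instability ends in collapse [KRZ, KP], and computations support this [N1, N2]. To my knowledge there has been no proof. The virial identity in $x$ alone gives blow-up on cylinders when the $y$-independent equation is already mass-supercritical [Lu], which is not the case for (1). The localized blow-up solutions of [BGT] are concentrated near a point from the start.

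The virial argument is itself an obstacle. For the mass-critical equation on $\mathbb R^d$, negative energy is known to imply finite-time blow-up in these cases:

- finite variance [Gl];
- radial data, or $d=1$ [OT];
- mass slightly above that of the ground state [MR].

In general one knows only blow-up in finite or infinite time [Na]. Yang [Y] recently removed the symmetry and variance assumptions for the 3D cubic equation with a multiplier adapted to the solution; see also [A1]. His errors are absorbed by a term $-\delta\|\nabla u\|_2^2$, which is absent in the mass-critical case. The preprint [A2] uses localized virial identities and local smoothing to study the mass distribution at a finite blow-up time. I have not been able to compare its local estimates with Lemma 4 below.

### New results

**Theorem 1 (collapse of the line soliton).** There is $L_0$ such that, for every $L\ge L_0$, equation (1) has a smooth solution $u$ with the following properties.

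(i) For all $n$ and all $t\le0$, $\ \|u(t)-e^{it}Q\|_{H^n}\le C_{n,L}\,e^{t/(2L)}$.

(ii) Every solution with data $u_0$ satisfying $\|u_0-u(0)\|_{H^1}\le1$ blows up at a positive time at most $CL$. In particular $u$ does.

Consequently, for every $n\geq1$ and $\delta\in(0,1)$, the $\delta$-ball around $Q$ in $H^n$ contains a nonempty open set of data that blow up before time $2L|\log\delta|+C_{n,L}$.

The hypothesis has the same form as in the NLS theorem of [RT1], and the conclusion is blow-up instead of departure from a neighbourhood. By scaling, the theorem applies on a fixed cylinder to all line solitons of large amplitude. It does not cover the whole range $L>1/\sqrt3$, and it does not describe the profile of the singularity.

Theorem 1 rests on the next two results.

**Theorem 2 (the nonlinear stage).** Let $\lambda_*$ be any positive real-analytic function on $\mathbb T_1$ with mean $1$. There is a smooth solution $(\lambda,S)$, with $\lambda>0$, of the long-wave system
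$$S_T+S_Y^2=\lambda^2,\qquad \lambda_T+2(\lambda S_Y)_Y=0,\qquad \lambda|_{T=0}=\lambda_*\tag{2}$$
on $(-\infty,0]\times\mathbb T_1$ with the following property. For $L\ge L_0(\lambda_*)$, equation (1) has a solution satisfying (i) and
$$\big\|u(t)-Q_{\lambda(t/L,\,y/L)}(x)\,e^{iLS(t/L,\,y/L)}\big\|_{H^2}\le C L^{-1/2}e^{t/(2L)},\qquad t\le0.\tag{3}$$
The constant $C$ depends only on $\lambda_*$.

**Theorem 3 (negative energy).** Let $u$ be a maximal $H^1$ solution of $iu_t+\Delta u+|u|^{4/d}u=0$ on $\Omega$. Put $q=2+4/d$, $M=\|u\|_2^2$ and $E=\frac12\|\nabla u\|_2^2-\frac1q\|u\|_q^q$.

(a) If $\Omega=\mathbb R^d$ and $E<0$, the lifespan of $u$ has length at most $C_dM^2/|E|$.

(b) If $\Omega=\mathbb R\times(\mathbb R/\ell\mathbb Z)$ or $(\mathbb R/\ell\mathbb Z)^2$, and $E\le-C\max(M,1)^3/\ell^2$ for a suitable absolute constant $C$, the lifespan has finite length.

On the cylinder, (b) is sharp up to the constant, because line solitons have $E=-M^3/(96\ell^2)$.

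### Method and notation

System (2) is elliptic, and short transverse waves can amplify errors by $e^{CL}$ on its time scale. A forward energy estimate therefore cannot justify it. We build an approximate solution with error $e^{-cL}$ (§§3–4). We then use a Carleman estimate to solve the linearized equation with a loss of only $e^{cL/2}$ (§5). The virial criterion is proved in §2 and applied in §6.

Let $L_\pm^\lambda=-\partial_x^2+\lambda^2-(2\pm1)Q_\lambda^2$ and $L_\pm=L^1_\pm$. We use the following classical facts, recalled in [RT1]. The operator $L_+$ has simple eigenvalues $-3$ and $0$, with eigenfunctions $Q^2$ and $Q'$. The operator $L_-$ has the simple eigenvalue $0$, with eigenfunction $Q$. The rest of both spectra is $[1,\infty)$. Also
$$\|Q_\lambda\|_2^2=4\lambda,\qquad L_+^\lambda\partial_\lambda Q_\lambda=-2\lambda Q_\lambda,\qquad \langle L_+^{-1}Q,Q\rangle=-1,$$
where $L_+$ is inverted on even functions. Inner products are real, and unlabelled norms are $L^2$ norms.

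## 2. A virial criterion with a movable cut

Let $\Omega$, $q$ and the equation be as in Theorem 3, and write $z=(z_1,\dots,z_d)$. If $\Omega=\mathbb R^d$, then $\ell>0$ is a free parameter. Let $\omega(s)=c(1-s^2)_+^4$ with $\int\omega=1$, and let $\omega^{\rm per}$ be its $\ell$-periodization.

If $iv_t+\Delta v=f_1+f_2$ on an interval $I$ with $|I|\le1$, then
$$\|v\|_{L^q_{t,z}}\lesssim\|v(\inf I)\|+\|f_1\|_{L^1_tL^2_z}+\|f_2\|_{L^{q'}_{t,z}}.\tag{4}$$
On $\mathbb R^d$ this is the Strichartz inequality. On $\mathbb R\times(\mathbb R/\ell\mathbb Z)$ it holds uniformly for $\ell\ge10$. This follows from the estimate $\|e^{it\Delta}f\|_{L^4([0,1]\times\mathbb R\times\mathbb T_1)}\lesssim\|f\|$ of [TT], by scaling, duality and the Christ–Kiselev lemma. On the torus we apply (4) only to functions supported in a proper band, which we regard as functions on the cylinder.

The first lemma controls the potential energy in a strip using only the derivative normal to the strip. Fix $j$, and for an interval $J$ put $\Omega_J=\{z:z_j\in J+\ell\mathbb Z\}$.

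**Lemma 4.** There are $\delta,C>0$, depending only on $d$, such that the following holds for $\ell\ge10$. If $u\in C(I_0;H^1)$ is a solution on a compact interval with $|I_0|\le1$, and $\|u(t)\|_{L^2(\Omega_{(-1,1)})}\le\delta$ on $I_0$, then
$$\int_{I_0}\!\int_\Omega\omega^{\rm per}(z_j)\big(|u|^q-|\partial_ju|^2\big)\le C.$$

*Proof.* For intervals $J$ whose concentric double $2J$ lies in $(-1,1)$, put
$$g_J(t)=|J|^{-1}\|\partial_ju(t)\|_{L^2(\Omega_{2J})}+\delta|J|^{-2}.$$
Let $t_0=\min I_0$. Let $X(t)$ be the supremum of $\|u\|_{L^q(I\times\Omega_J)}$ over all such $J$ and all intervals $I\subset[t_0,t]$ with $\int_Ig_J\le\delta$. Then $X(t_0)=0$. Also $0\le X(t')-X(t)\le\|u\|_{L^q([t,t']\times\Omega)}$ for $t\le t'$, so $X$ is continuous. By subdividing in time, for every interval $I\subset[t_0,t]$,
$$\int_I\!\int_{\Omega_J}|u|^q\le X(t)^q\Big(1+\delta^{-1}\!\int_Ig_J\Big).\tag{5}$$

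We use Whitney covers of an open interval $O$. Such a cover consists of intervals $J'$ of lengths $2^{-n}|O|$, boundedly many for each $n$, with $2J'\subset O$ and all points of $2J'$ at distance comparable to $|J'|$ from $\partial O$.

Take $(I,J)$ as in the definition of $X(t)$. Let $\chi(z_j)$ be a rescaled smooth bump, equal to $1$ on $J$ and supported in $2J$, extended periodically. Then
$$(i\partial_t+\Delta)(\chi u)=(2\chi'\partial_ju+\chi''u)-\chi|u|^{q-2}u.$$
The first term on the right has $L^1L^2$ norm $\lesssim\int_Ig_J\le\delta$. For a Whitney interval $J'$ of $2J$ we have $\chi^{q'}\lesssim2^{-4n}$ on $J'$ and $g_{J'}\lesssim4^ng_J$. So (5) gives
$$\int_I\!\int\chi^{q'}|u|^q\lesssim\sum_n2^{-4n}4^nX(t)^q\lesssim X(t)^q.$$
By (4), $X\lesssim\delta+X^{q-1}$. For small $\delta$, continuity gives $X\lesssim\delta$ on $I_0$.

Now take a Whitney cover of $(-1,1)$. For each of its intervals $J$ we have $\omega\approx|J|^4$ on $2J$. By (5),
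$$\int_{I_0}\!\int\omega^{\rm per}|u|^q\lesssim\sum_J|J|^4\Big(1+\int_{I_0}g_J\Big)\lesssim1+\int_{I_0}\big\|(\omega^{\rm per})^{1/2}\partial_ju\big\|\,dt.$$
Young's inequality finishes the proof. ∎

Put $\nu=\min(\delta^2/9,1/10)$. Given $N\ge\max(M,1)$, set $h=\nu\ell/N$ and
$$\varphi=\mathrm{dist}(\cdot,\ell\mathbb Z)^2*h^{-1}\omega(\cdot/h),\qquad V_a(t)=\int\sum_j\varphi(z_j-a_j)\,|u(t)|^2,\qquad a\in(\mathbb R/\ell\mathbb Z)^d.$$
Minimizing over $a$ places the concave part of the weight where there is little mass. The same observation is known for means on the circle [HH].

**Proposition 5.** There is $K=K(d)$ with the following property. Let $a$ minimize $V_a(0)$, and put
$$P(t)=V_a(0)+V_a'(0)t+\big(8E+KN^3/\ell^2\big)t^2.$$
If $P<0$ on $[t_1,t_2]$, where $t_1\ge0$ and $t_2=t_1+\ell^2/N^2$, then $u$ blows up no later than $t_2$.

*Proof.* The statement is scale invariant, so assume $h=1$. Then $N=\nu\ell$, $\ell\ge10$, $N^3/\ell^2=\nu^3\ell$ and $t_2-t_1\ge1$. Moreover
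$$\varphi''=2-2\ell\,\omega^{\rm per}(\cdot-\ell/2).$$
Let $F(t)=\min_bV_b(t)\ge0$.

*Step 1.* Suppose that
$$V_b(t)\le F(t)+\nu\ell.\tag{6}$$
Let $m_j$ be the mass of $u(t)$ in the set $\{\mathrm{dist}(z_j-b_j,\ell/2+\ell\mathbb Z)<1\}$. The second difference $\varphi(s+4)+\varphi(s-4)-2\varphi(s)$ equals $\varphi''*(4-|\cdot|)_+$. It is at most $32$ everywhere, and at most $32-4\ell$ within distance $1$ of $\ell/2+\ell\mathbb Z$. Hence
$$-2\nu\ell\le V_{b+4e_j}+V_{b-4e_j}-2V_b\le32\nu\ell-4\ell m_j,$$
so $m_j\le\delta^2$.

With $\omega_j=\omega^{\rm per}(z_j-b_j-\ell/2)$, the localized virial identity reads
$$V_b''=16E+2\ell\sum_j\int\Big(\tfrac4{d+2}\,\omega_j|u|^q-4\omega_j|\partial_ju|^2+\omega_j''|u|^2\Big).$$
If (6) holds on $[t_0,t_0+\tau]$ with $\tau\le1$, Lemma 4 therefore gives
$$V_b'(t_0+\tau)-V_b'(t_0)\le16E\tau+C_1\ell.\tag{7}$$

*Step 2.* Suppose that $u$ exists on $[0,t_2]$. The function $G=F-P$ vanishes at $0$ and is positive on $[t_1,t_2]$. So its minimum over $[0,t_2]$ is attained at some $t_0<t_1$.

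Let $b$ minimize $V_b(t_0)$, taking $b=a$ if $t_0=0$. Then $V_b'(t_0)=P'(t_0)$. For $t_0>0$ this holds because $V_b-P$ has a minimum at $t_0$.

Let $\tau_0=\min(1,\nu/(2C_1))$ and $t=t_0+\tau$ with $0\le\tau\le\tau_0$. As long as (6) holds on $[t_0,t]$, integrating (7) gives
$$0\le V_b(t)-F(t)\le(V_b-P)(t)-G(t_0)\le C_1\ell\tau-K\nu^3\ell\tau^2.$$
The right side is at most $\nu\ell/2$, so (6) persists up to $\tau=\tau_0$. For $K=2C_1/(\nu^3\tau_0)$ the right side is negative at $\tau_0$, a contradiction. ∎

**Proof of Theorem 3.** Let $N=\max(M,1)$ and suppose $4E\le-KN^3/\ell^2$. Take any time in the lifespan as the origin. After reversing time if necessary, $V_a'(0)\le0$. Then $P(t)\le dN\ell^2/4-4|E|t^2$ for $t\geq0$. So every time in the lifespan lies within
$$C\big(\ell\sqrt{N/|E|}+\ell^2/N^2\big)$$
of an endpoint. This proves (b).

For (a), choose $\ell^2=KN^3/(4|E|)$. Negative energy forces $M\ge c_d$ by the Gagliardo–Nirenberg inequality, so $N\lesssim M$ and the bound follows. ∎

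## 3. The long-wave solution

From now on $\varepsilon=1/L$, $T=\varepsilon t$ and $Y=\varepsilon y$. Constants may depend on $\lambda_*$, but not on $\varepsilon$ unless we say so.

With $v=2S_Y$ and $W=v+2i\lambda$, system (2) gives the complex Hopf equation $W_T+WW_Y=0$. We solve it by complex characteristics, as in the theory of free convolution [Bi].

Write $\lambda_*=\sum\hat\lambda_ne^{inY}$. On the half-cylinder $\mathcal C=\{\zeta=\xi+is:\xi\in\mathbb T_1,\ s\ge0\}$, put
$$W_*(\zeta)=2i\Big(1+2\sum_{n\ge1}\hat\lambda_ne^{in\zeta}\Big).$$
This function is holomorphic across $s=0$. Its imaginary part is twice the Poisson extension of $\lambda_*$, so it is bounded below by a positive constant. Define real $T$ and $Y$ by
$$Y=\zeta+TW_*(\zeta),\qquad\text{that is,}\qquad T=-s/\mathrm{Im}\,W_*,\quad Y=\xi+T\,\mathrm{Re}\,W_*.$$
Then $\mathcal J\,d\zeta=dY-W_*\,dT$, where $\mathcal J=1+TW_*'$.

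The Schwarz–Pick lemma gives $|TW_*'|<1$, so $\mathcal J\ne0$. Thus $\zeta\mapsto(T,Y)$ is a proper local diffeomorphism from $\mathcal C$ to $(-\infty,0]\times\mathbb T_1$. It maps interior to interior and is the identity on the boundary. It is therefore a one-sheeted covering, hence a diffeomorphism.

Set $W=v+2i\lambda=W_*(\zeta)$ and
$$Z=S+im=T+iY+\tfrac14T(W-2i)^2+2\sum_{n\ge1}n^{-1}\hat\lambda_ne^{in\zeta}.$$
Differentiation gives $dZ=\frac12W\,dY-\frac14W^2\,dT$. Equivalently,
$$2S_Y=v,\qquad S_T+S_Y^2=\lambda^2,\qquad m_Y=\lambda,\qquad m_T+vm_Y=0.\tag{8}$$
In particular (2) holds. We also have
$$\partial_T+W\partial_Y=2i\lambda\,\bar{\mathcal J}^{-1}(\partial_\xi+i\partial_s).\tag{9}$$

The functions $T+s/2$, $W-2i$, $\mathcal J^{-1}-1$ and $Z-T-iY$ extend holomorphically in $(\xi,s)$ to a complex neighbourhood of $\mathcal C$ of fixed width. There they are $O((1+|s|)e^{-\mathrm{Re}\,s})$. In particular, they and all their derivatives are $O(e^{3T/2})$.

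## 4. An exponentially accurate approximate solution

The function $a(T,Y,x)e^{iS/\varepsilon}$ solves (1) exactly when $\mathcal G(a,S)=0$, where
$$\mathcal G(a,S)=a_{xx}+|a|^2a-(S_T+S_Y^2)a+i\varepsilon(a_T+2S_Ya_Y+S_{YY}a)+\varepsilon^2a_{YY}.$$

**Proposition 6.** There is $c_0>0$ such that for small $\varepsilon$ there is a function $A(T,Y,x)$, even in $x$, satisfying for every multi-index $\alpha$ and all $T\le0$
$$\|\partial_{T,Y}^\alpha(A-Q_\lambda)\|_{H^4_x}\le C_\alpha\varepsilon e^{3T/2},\qquad\|\partial^\alpha_{T,Y}\mathcal G(A,S)\|_{H^2_x}\le C_\alpha e^{-c_0/\varepsilon}e^{3T/2}.$$

*Proof.* We iterate about $1/\varepsilon$ times on shrinking analytic scales, as in Neishtadt's averaging theorem [Ne].

*Step 1: norms.* For Banach-valued functions on $\mathcal C$, put
$$|f|=\|e^{3s/4}f\|_{H^2(\mathcal C)},\qquad\|f\|_r=\sum_\alpha\frac{r^{|\alpha|}2^{-\alpha_2}}{|\alpha|!}\,\big|\partial_\xi^{\alpha_1}\partial_s^{\alpha_2}f\big|.$$
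Leibniz' rule and the inequality $(n+1)h(r-h)^n\le r^{n+1}$ give
$$\|fg\|_r\lesssim\|f\|_r\|g\|_r,\qquad\|\nabla f\|_{r-h}\lesssim h^{-1}\|f\|_r.\tag{10}$$
By §3 there is $r_0\in(0,1]$ such that every coefficient below is a constant plus a function with finite $\|\cdot\|_{r_0}$ norm. This includes $Q_\lambda$, the operators that depend analytically on $\lambda$, and the coefficients of $\partial_T,\partial_Y$ in the variables $(\xi,s)$.

We claim that $(\partial_\xi+i\partial_s)z=g$ has a solution, linear in $g$, with
$$\|z\|_r+\|\nabla z\|_r\lesssim\|g\|_r\quad\text{uniformly for }r\le r_0.\tag{11}$$
For the $n$-th Fourier coefficient in $\xi$, the function $y_n=e^{3s/4}z_n$ must satisfy
$$y_n'+(n-\tfrac34)y_n=-ie^{3s/4}g_n.$$
Integrate from $0$ if $n\ge1$, and from $\infty$ if $n\le0$. Then $(1+|n|)\|y_n\|\lesssim\|e^{3s/4}g_n\|$. Together with the equation, this gives $|z|\lesssim|g|$ and $|\partial_\xi^{k+1}z|\lesssim|\partial_\xi^kg|$, uniformly in $k$.

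If $\alpha_2\ge1$ and $\alpha'=\alpha+(1,-1)$, the equation gives
$$|\partial^\alpha z_\xi|\le|\partial^{\alpha'}z_\xi|+|\partial^{\alpha'}g|.$$
The weight of $\alpha$ is half that of $\alpha'$. Summing at each order $|\alpha|$ and absorbing, we get $\|z_\xi\|_r\lesssim\|g\|_r$. Now (11) follows from the equation.

*Step 2: the equations.* The unknown is $U=(b,z)$, where $b$ takes values in $H^4_{\rm even}(\mathbb R;\mathbb C)$ and $z$ in $\mathbb C$. Let $\|U\|_r=\|b\|_r+\|z\|_r+\|\nabla z\|_r$. Put $a=Q_\lambda+b$ and $\tilde S+i\tilde m=Z+z$. Let $\Pi$ be the projection onto the real orthogonal complement of $iQ_\lambda$ in $L^2_x$. Define $F=(F_1,F_2,F_3)$, with values in $H^2_{\rm even}\times\mathbb R^2$, by
$$F_1=\Pi\,\mathcal G(a,\tilde S),\qquad F_2=\int|a|^2dx-4\tilde m_Y,\qquad F_3=\tilde m_T+2\tilde S_Y\tilde m_Y+\frac\varepsilon2\,\mathrm{Im}\!\int\bar aa_Y\,dx.$$
The component of $\mathcal G$ removed by $\Pi$ is recovered from the local mass identity
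$$\mathrm{Im}\int\bar a\,\mathcal G(a,\tilde S)\,dx=\frac\varepsilon2\Big(\partial_TF_2+\partial_Y(2\tilde S_YF_2+4F_3)\Big).\tag{12}$$

By (8), $F(0)=0$ when $\varepsilon=0$. Let $\Lambda$ be the differential of $F$ at $U=0$, $\varepsilon=0$. Write $b=p+iq$, $z=z_1+iz_2$ and $D=\partial_T+v\partial_Y$. Then
$$\Lambda U=\big(-L_+^\lambda p-(Dz_1)Q_\lambda-iL_-^\lambda q,\quad 2\langle Q_\lambda,p\rangle-4\partial_Yz_2,\quad Dz_2+2\lambda\partial_Yz_1\big).$$
If $\Pi f_1=f_1$, the equation $\Lambda U=f$ is solved by
$$(\partial_T+W\partial_Y)z=\tfrac\lambda2f_2+\lambda\big\langle Q_\lambda,(L_+^\lambda)^{-1}\mathrm{Re}f_1\big\rangle+if_3,$$
$$p=-(L_+^\lambda)^{-1}\mathrm{Re}f_1+\frac{Dz_1}{2\lambda}\,\partial_\lambda Q_\lambda,\qquad q=-(L^\lambda_-)^{-1}\mathrm{Im}f_1,$$
where $L_-^\lambda$ is inverted on $Q_\lambda^\perp$. By (9) and (11), this defines a right inverse $\Lambda^{-1}$ with $\|\Lambda^{-1}f\|_r\lesssim\|f\|_r$.

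*Step 3: iteration.* The map $F$ is polynomial in $(b,\nabla z)$ and their derivatives. Each $(T,Y)$-derivative of $(b,\nabla z)$ comes with a factor $\varepsilon$. So by (10), if $\|U\|_r,\|U'\|_r\le\delta\le1$, then
$$\|F(U)-F(U')-\Lambda(U-U')\|_{r-h}\lesssim\big(\delta+\varepsilon/h+\varepsilon^2/h^2\big)\|U-U'\|_r.\tag{13}$$
Set $U_0=0$ and $U_{k+1}=U_k-\Lambda^{-1}F(U_k)$. For the pair $U_{k+1},U_k$, the left side of (13) is $\|F(U_{k+1})\|_{r-h}$.

At $U=0$ we have $\mathrm{Im}F_1=O(\varepsilon)$, $\mathrm{Re}F_1=O(\varepsilon^2)$ and $F_2=F_3=0$. So $\|U_1\|_{r_0}=O(\varepsilon)$, and the $z$-component of $U_1$ is $O(\varepsilon^2)$. With $h=r_0/2$, (13) gives $\|F(U_1)\|_{r_0/2}=O(\varepsilon^2)$.

In all later steps take $h=C'\varepsilon$ with $C'$ large and fixed. By induction, each step halves the residual, and $U_k-U_1=O(\varepsilon^2)$. After $\lfloor r_0/(4C'\varepsilon)\rfloor$ such steps we have, in the norm $\|\cdot\|_{r_0/4}$,
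$$b=O(\varepsilon),\qquad z=O(\varepsilon^2),\qquad F=O(e^{-c_0/\varepsilon}).$$
Since $\langle a,Q_\lambda\rangle$ is bounded below, (12) shows that $\mathcal G(a,\tilde S)$ and its derivatives are $O(e^{-c_0/\varepsilon}e^{3T/2})$.

Finally put $A=ae^{iz_1/\varepsilon}$. Then $\mathcal G(A,S)=e^{iz_1/\varepsilon}\mathcal G(a,\tilde S)$, and both estimates follow because $z_1/\varepsilon=O(\varepsilon)$. ∎

## 5. Correction to an exact solution

### 5.1 The mass coordinate

Replace $y$ by $\theta=m(\varepsilon t,\varepsilon y)/\varepsilon\in\mathbb T_L$. By (8), $\partial_y$ becomes $\lambda\partial_\theta$, and $\partial_t+v\partial_y$ becomes $\partial_t$. Sobolev norms in the two coordinate systems are uniformly equivalent. Put
$$\mathfrak e(t)=\varepsilon e^{\varepsilon t}.$$
Derivatives of $\lambda$ in $(t,\theta)$ of order $j\ge1$ are $O(\varepsilon^{j-1}\mathfrak e)$.

We seek $u=(A+\lambda^{1/2}w)e^{iS/\varepsilon}$ with $w=p+iq$ even in $x$. The factor $\lambda^{1/2}$ cancels the term $i\varepsilon S_{YY}w$. Equation (1) becomes
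$$\mathcal Pw:=w_t-\mathcal L_-q+i\mathcal L_+p=f_0+\mathcal Ew+\mathcal N(w),\qquad\mathcal L_\pm=L_\pm^\lambda-\partial_\theta\lambda^2\partial_\theta.\tag{14}$$
Here $f_0=i\lambda^{-1/2}\mathcal G(A,S)$. The operator $\mathcal E$ multiplies $w$ and $\bar w$ by coefficients coming from $A-Q_\lambda$ and from derivatives of $\lambda$, so $\|\mathcal E\|_{H^2\to H^2}\lesssim\mathfrak e$. The term $\mathcal N$ collects the quadratic and cubic terms. On the unit ball of $H^2$,
$$\|\mathcal N(w)-\mathcal N(w')\|_{H^2}\lesssim(\|w\|_{H^2}+\|w'\|_{H^2})\|w-w'\|_{H^2}.\tag{15}$$

The point of the coordinate $\theta$ is that the band of unstable frequencies is $0<|k|<\sqrt3$, whatever the value of $\lambda$.

### 5.2 The unstable band

**Lemma 7.** There are $\delta,c,K_0>0$ and smooth maps $\mu\mapsto\sigma(\mu)\in\mathbb R$ and $\mu\mapsto\psi_\mu\in\mathcal S_{\rm even}(\mathbb R;\mathbb R)$ on $[0,3+3\delta]$ such that
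$$(L_++\mu)(L_-+\mu)\psi_\mu=-\sigma(\mu)\psi_\mu.$$
Moreover, for even $p$ and $0\le\mu\le3+\delta$,
$$\langle(L_++\mu)p,p\rangle+K_0\langle p,\psi_\mu\rangle^2\ge c\|p\|^2.\tag{16}$$

*Proof.* We work with even functions. Put $M_\mu=(L_++\mu)(L_-+\mu)$. For $\sigma>-1$, the operator $M_\mu+\sigma:H^4\to L^2$ is a compact perturbation of the invertible operator $(1+\mu-\partial_x^2)^2+\sigma$. So it is Fredholm of index zero.

For $0<\mu\le3$ define
$$-\sigma(\mu)=\inf_{p\ne0}\frac{\langle(L_++\mu)p,p\rangle}{\langle(L_-+\mu)^{-1}p,p\rangle}.$$
For $\mu<3$ the infimum is negative. It is attained, because a normalized minimizing sequence is bounded in $H^1$ and the potential term is compact. For $\mu=3$ it is zero, attained at $p=Q^2$. In both cases $\psi_\mu=(L_-+\mu)^{-1}p$ is an eigenfunction.

The operator $M_\mu$ is symmetric for the inner product $\langle(L_-+\mu)\cdot,\cdot\rangle$, and its quadratic form is positive on a hyperplane. Hence $-\sigma(\mu)$ is its only nonpositive eigenvalue, and it is algebraically simple. For $\mu=0$ take $\sigma=0$ and $\psi_0=Q$. This eigenvalue is algebraically simple because $\langle L_+^{-1}Q,Q\rangle\ne0$.

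Each of these eigenpairs continues locally to a real-analytic branch. Along a branch,
$$-\sigma\langle(L_++\mu)^{-1}\psi,\psi\rangle=\langle(L_-+\mu)\psi,\psi\rangle\quad(0\le\mu<3),\tag{17}$$
$$\sigma\langle\psi,Q^2\rangle=(3-\mu)\langle(L_-+\mu)\psi,Q^2\rangle.$$
These identities show that the branches through $\mu=0$ and $\mu=3$ have $\sigma>0$ just inside $(0,3)$. By uniqueness, after normalization, the local branches form one branch on a neighbourhood of $[0,3]$. Inverting $(1+\mu-\partial_x^2)^2+\sigma$ and bootstrapping shows that $\mu\mapsto\psi_\mu$ is smooth into $\mathcal S$.

Fix $\mu\in[0,3]$ and put $H=L_++\mu-c$ with $c>0$ small. Then $H$ is invertible and has exactly one negative eigenvalue. Also $\langle H^{-1}\psi_\mu,\psi_\mu\rangle<0$, for the following reasons:

- for $\mu=0$, because $\langle L_+^{-1}Q,Q\rangle=-1$;
- for $0<\mu<3$, by (17);
- for $\mu=3$, because $\langle\psi_3,Q^2\rangle\ne0$.

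The space $\psi_\mu^\perp$ is $H$-orthogonal to the negative direction $H^{-1}\psi_\mu$, so $H\ge0$ on it. Decomposing $p$ accordingly gives (16) with $K_0=|\langle H^{-1}\psi_\mu,\psi_\mu\rangle|^{-1}$. The inequality persists for nearby $\mu$ with $c/2$ in place of $c$. Compactness gives uniform constants. ∎

Extend $\sigma$ to a smooth compactly supported function. Let $\chi$ be a smooth cutoff on $[0,\infty)$, equal to $1$ on $[0,3+\delta]$ and vanishing beyond $3+2\delta$. Let $\Psi:L^2(\mathbb T_L)\to L^2(\mathbb R\times\mathbb T_L)$ be the Fourier multiplier in $\theta$ with symbol $\chi(k^2)\psi_{k^2}(x)$. Let $(\mathcal Uf)(x,\theta)=\lambda^{1/2}f(\lambda x,\theta)$, which is unitary. Define
$$B=\lambda\,\mathcal U\Psi,\qquad\Sigma=\lambda^2\sigma(-\partial_\theta^2)\lambda^2,\qquad\tilde{\mathcal L}_+=\mathcal L_++K_0BB^*.$$
These operators depend on $t$ and preserve real functions. The operator $\Sigma$ is self-adjoint and uniformly bounded on $L^2(\mathbb T_L)$.

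**Lemma 8.** In operator norm from $L^2(\mathbb T_L)$ to any $H^n$,
$$\|B\|\lesssim1,\qquad\|\partial_tB\|+\|\partial_t(\mathcal L_-B)\|+\|\mathcal L_+\mathcal L_-B+B\Sigma\|\lesssim\mathfrak e.\tag{18}$$
For small $\varepsilon$ and $p$ even in $x$, we have $\langle\tilde{\mathcal L}_+p,p\rangle\gtrsim\|p\|_{H^1}^2$.

*Proof.* For a fixed Schwartz function $\mathcal K$ on $\mathbb R^2$,
$$Bg(x,\theta)=\lambda^{3/2}\int_{\mathbb R}\mathcal K(\lambda x,\theta-\theta')g(\theta')\,d\theta',\qquad\lambda=\lambda(t,\theta).$$
Young's inequality bounds this operator and its derivatives. The multiplier $\sigma(-\partial_\theta^2)$ also has a Schwartz kernel.

A derivative falling on $\lambda$ costs $O(\mathfrak e)$. So does moving a power of $\lambda$ through either convolution, since $|\lambda(t,\theta)-\lambda(t,\theta')|\lesssim\mathfrak e|\theta-\theta'|$. Modulo such terms,
$$\mathcal L_+\mathcal L_-B\equiv\lambda^5\mathcal U(L_+-\partial_\theta^2)(L_--\partial_\theta^2)\Psi=-\lambda^5\mathcal U\Psi\sigma(-\partial_\theta^2)\equiv-B\Sigma.$$
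This proves (18).

Let $R=\varepsilon^{-1/2}$, and suppose first that $p$ is supported in $|x|\le2R$. Put $\tilde p=\lambda\mathcal U^{-1}p$. Then $\|\partial_\theta\tilde p-\lambda\mathcal U^{-1}\partial_\theta p\|\lesssim\varepsilon R\|p\|_{H^1}$. Therefore
$$\langle\tilde{\mathcal L}_+p,p\rangle=\langle(L_+-\partial_\theta^2)\tilde p,\tilde p\rangle+K_0\|\Psi^*\tilde p\|^2+o(1)\|p\|_{H^1}^2\ge c\|p\|^2-o(1)\|p\|_{H^1}^2.$$
Here we applied (16) to each Fourier mode with $k^2\le3+\delta$, and $L_++k^2\ge\delta$ to the others.

If $p$ is supported in $|x|\ge R$, then $\langle\mathcal L_+p,p\rangle\ge c\|p\|^2$, because $Q_\lambda$ is small there.

For general $p$, use an even partition $\chi_1^2+\chi_2^2=1$ in $x$ at scale $R$. The localization error is $O(R^{-2})\|p\|^2$, and $\|B^*(1-\chi_1)\|=o(1)$. So the displayed lower bound holds for all even $p$. Combining it with the elementary bound $\langle\tilde{\mathcal L}_+p,p\rangle\ge c\|p\|_{H^1}^2-C\|p\|^2$ gives the claim. ∎

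### 5.3 Weighted linear estimates

Put $\eta_0=\min(1,c_0/24)$. For $t\le0$ define
$$\eta(t)=\eta_0\exp\Big(\frac{\varepsilon t}{12}+C_0(e^{\varepsilon t}-1)\Big),\qquad\Phi(t)=\int_{-\infty}^t\eta,\qquad\rho_\beta=e^{-\Phi-\beta\varepsilon t}.$$
The constant $C_0>0$ is fixed in Lemma 10 and depends only on $\lambda_*$. We have
$$\eta\approx e^{\varepsilon t/12},\qquad\eta'=\eta\Big(\frac\varepsilon{12}+C_0\mathfrak e\Big),\qquad\mathfrak e\lesssim\varepsilon\eta^3,\qquad0\le\Phi\le\frac{c_0}{2\varepsilon}.\tag{19}$$
Define
$$\|f\|_{\beta,n}=\|\rho_\beta f\|_{L^2((-\infty,0];H^n)},\qquad[f]_{\beta,n}=\|f\|_{\beta,n}+\|\rho_\beta f\|_{L^\infty((-\infty,0];H^n)}.$$
These norms increase with $\beta$, and $\|\mathfrak ef\|_{\beta+1,n}=\varepsilon\|f\|_{\beta,n}$.

Let $\tilde{\mathcal P}$ be $\mathcal P$ with $\mathcal L_+$ replaced by $\tilde{\mathcal L}_+$. This modification removes the instability.

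**Lemma 9.** For $f$ even in $x$, the equation $\tilde{\mathcal P}w=f$ has an even solution $w\in C((-\infty,0];H^2)$, linear in $f$, with $[w]_{2/3,2}\lesssim\|f\|_{1,2}$.

*Proof.* By density, assume that $f$ is smooth and vanishes near $t=-\infty$, and solve forward from zero. This is possible because, in the original variables, the equation is the free Schrödinger equation with a perturbation bounded on each $H^n$.

For a small constant $\gamma$ put
$$\mathcal H=\langle\tilde{\mathcal L}_+p,p\rangle+\langle\mathcal L_-q,q\rangle+\gamma^2\eta^2\|w\|^2.$$
We need this form for both parities in $x$. On even functions, $\tilde{\mathcal L}_+$ is coercive and $\mathcal L_-\ge0$. On odd functions, $\mathcal L_-$ is coercive and $\tilde{\mathcal L}_+\ge0$. In either case, with constants independent of $\gamma$,
$$\gamma\eta\|p\|\|q\|+\gamma^2\eta^2\|w\|_{H^1}^2\lesssim\mathcal H\lesssim\|w\|_{H^1}^2.$$
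Differentiating, we obtain
$$\mathcal H'\le2\gamma^2\eta^2\langle(\mathcal L_--\tilde{\mathcal L}_+)p,q\rangle+C\mathfrak e\|w\|_{H^1}^2+2\frac{\eta'}\eta\mathcal H+C\mathcal H^{1/2}\|f\|_{H^1}.$$
The operator $\mathcal L_--\tilde{\mathcal L}_+$ is bounded on $L^2$, so the first term is $O(\gamma\eta\mathcal H)$. Choose $\gamma$ small, and then $\varepsilon$ small. By (19),
$$\mathcal H'\le(\eta+\varepsilon/6)\mathcal H+C\eta^{-1}\|f\|_{H^1}^2.$$
For $\beta\ge1/2$ and $\rho=\rho_{\beta-1/24}$, it follows that
$$\sup\rho^2\mathcal H+\int\eta\rho^2\mathcal H\lesssim\int\eta^{-1}\rho^2\|f\|_{H^1}^2.$$
Hence, for either parity,
$$[w]_{\beta-1/6,1}\lesssim\|f\|_{\beta,1}.\tag{20}$$

Now let $X$ be $\partial_x$ or $\lambda\partial_\theta$. Since $\partial_\theta\lambda^2\partial_\theta=(\lambda\partial_\theta)^2+\lambda_\theta\,\lambda\partial_\theta$, we have
$$\|(\tilde{\mathcal P}X-X\tilde{\mathcal P})w\|_{H^1}\lesssim\|w\|_{H^1}+\mathfrak e\|w\|_{H^2}.$$
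Apply (20) to $w$ with $\beta=1$, and to $Xw$ with $\beta=5/6$. This gives $[w]_{2/3,2}\lesssim\|f\|_{1,2}+\varepsilon[w]_{2/3,2}$, and the last term is absorbed. ∎

The instability itself is carried by a scalar equation. We solve it by duality from a Carleman estimate, in the manner of Hörmander [Hö].

**Lemma 10.** For a suitable $C_0$ and small $\varepsilon$, the equation $\ddot\phi-\Sigma\phi=g$ on $(-\infty,0]\times\mathbb T_L$ has a solution, linear in $g$, with
$$[\phi]_{1/2,0}+[\dot\phi]_{1/2,0}\lesssim\varepsilon^{-1/2}\|g\|_{2/3,0}.$$

*Proof.* Put $\rho=\rho_{1/2}$ and $\alpha=-\rho'/\rho=\eta+\varepsilon/2$. For fixed $C_0$ and small $\varepsilon$, (19) gives
$$\mathfrak e\le\alpha,\qquad0\le\alpha'\le\alpha^2,\qquad0\le\alpha''\le\alpha\alpha'.$$
Let $z\in C_c^\infty((-\infty,0);L^2(\mathbb T_L))$ and $h=z/\rho$. Then $\rho^{-1}(\ddot z-\Sigma z)=P_1h+P_2h$, where
$$P_1=\partial_t^2+\alpha^2-\Sigma,\qquad P_2=-2\alpha\partial_t-\alpha'.$$
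Write $\mathcal D=\|\dot h\|^2+\alpha^2\|h\|^2$. Integration by parts in time gives
$$2\int\langle P_1h,P_2h\rangle=4\int\alpha'\mathcal D+2\int\alpha''\langle\dot h,h\rangle-2\int\alpha\langle\dot\Sigma h,h\rangle.\tag{21}$$
The second term on the right is at most $\int\alpha'\mathcal D$ in absolute value.

For the third term we use the exact identity $\dot\Sigma=b\Sigma+\Sigma b$, where $b=2\lambda_t/\lambda$. It gives
$$\langle\dot\Sigma h,h\rangle=2\langle bh,\ \ddot h+\alpha^2h-P_1h\rangle.$$
We have $|b|\lesssim\mathfrak e$ and $|\partial_t(\alpha b)|\lesssim\alpha^2\mathfrak e$. Integrate the $\ddot h$ term by parts and use Young's inequality on the $P_1h$ term. The result is
$$2\Big|\int\alpha\langle\dot\Sigma h,h\rangle\Big|\le\int\|P_1h\|^2+C_*\int\alpha\,\mathfrak e\,\mathcal D.$$
The constant $C_*$ depends only on $\lambda_*$, and not on $C_0$.

Choose $C_0=C_*$. For small $\varepsilon$,
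$$C_*\alpha\mathfrak e=C_0\eta\mathfrak e+\tfrac12C_0\varepsilon\mathfrak e\le\eta\big(C_0\mathfrak e+\varepsilon/12\big)=\alpha'.$$
Then (21) yields $\int\|P_1h+P_2h\|^2\ge2\int\alpha'\mathcal D$. Since $\alpha'\alpha^2\gtrsim\varepsilon e^{\varepsilon t/3}$, we conclude that
$$\varepsilon^{1/2}\|\rho_{2/3}^{-1}z\|_{L^2_{t,\theta}}\lesssim\|\rho^{-1}(\ddot z-\Sigma z)\|_{L^2_{t,\theta}}.$$

Thus the functional $\rho^{-1}(\ddot z-\Sigma z)\mapsto\int\langle g,z\rangle$ is well defined, with norm $\lesssim\varepsilon^{-1/2}\|g\|_{2/3,0}$. Let $\rho\phi$ be its Riesz representative in the closure of its domain. Then $\ddot\phi=\Sigma\phi+g$, and both $\|\phi\|_{1/2,0}$ and $\|\ddot\phi\|_{1/2,0}$ satisfy the stated bound. The weight $\rho$ varies by a bounded factor on unit time intervals, so Sobolev's inequality on those intervals gives the remaining bounds. ∎

### 5.4 Proof of Theorem 2

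*An approximate right inverse.* Given an even $f$, let $w_1$ be the solution from Lemma 9. Put $g=K_0B^*\mathrm{Re}\,w_1$, so that $\mathcal Pw_1=f-iBg$. Let $\phi$ be given by Lemma 10, and put
$$w_2=\mathcal L_-B\phi+iB\dot\phi.$$
A direct computation gives
$$\mathcal Pw_2=iBg+\partial_t(\mathcal L_-B)\phi+i(\partial_tB)\dot\phi+i(\mathcal L_+\mathcal L_-B+B\Sigma)\phi.$$
By (18), the linear map $\mathcal Rf=w_1+w_2$ satisfies
$$[\mathcal Rf]_{1/2,2}\lesssim\varepsilon^{-1/2}\|f\|_{1,2},\qquad\|(\mathcal P-\mathcal E)\mathcal Rf-f\|_{1,2}\lesssim\varepsilon^{1/2}\|f\|_{1,2}.$$
A Neumann series now gives an exact right inverse $\mathcal R'$ of $\mathcal P-\mathcal E$ that satisfies the first bound.

*The fixed point.* We solve $f=f_0+\mathcal N(\mathcal R'f)$ in the ball $\|f\|_{1,2}\le e^{-3c_0/(4\varepsilon)}$. Proposition 6 gives $\|f_0\|_{1,2}\lesssim\varepsilon^{-1}e^{-c_0/\varepsilon}$. On the ball, (19) shows that $w=\mathcal R'f$ satisfies
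$$\|w(t)\|_{H^2}\lesssim\varepsilon^{-1/2}e^{-c_0/(4\varepsilon)}e^{\varepsilon t/2}.\tag{22}$$
Also $\rho_1=e^\Phi\rho_{1/2}^2\le e^{c_0/(2\varepsilon)}\rho_{1/2}^2$. By (15), the map $f\mapsto\mathcal N(\mathcal R'f)$ has Lipschitz constant $O(\varepsilon^{-1}e^{-c_0/(4\varepsilon)})$ on the ball.

For small $\varepsilon$ the contraction principle therefore gives a solution of (14), and hence a solution $u\in C((-\infty,0];H^2)$ of (1). Proposition 6 and (22) give (3). Since $\lambda-1$ and $S-T$ are $O(e^{3T/2})$ with all derivatives, (i) holds for $n=2$.

*Higher regularity.* Fix $L$; constants may now depend on it. Suppose that $g=e^{-it}u-Q$ is $O(e^{\varepsilon t/2})$ in $H^n$, where $n\ge2$. Let $D_h$ be a spatial difference quotient and let $|\alpha|=n-1$. The function $g_h=D_h\partial^\alpha g$ solves the equation linearized at $Q$, with a source whose $H^1$ norm is
$$\lesssim e^{\varepsilon t/2}(1+\|D_hg\|_{H^n}),$$
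uniformly in $h$.

The conserved quadratic energy of the linearized equation is $\|g_h\|_{H^1}^2+O(\|g_h\|^2)$. For fixed $h$ it tends to zero as $t\to-\infty$. Moreover $\|g_h\|\lesssim e^{\varepsilon t/2}$ uniformly in $h$. So the finite quantity $X(t)=\sup_{\tau\le t}\|D_hg(\tau)\|_{H^n}$ satisfies
$$X^2\lesssim e^{\varepsilon t}+e^{\varepsilon t/2}(X+X^2).$$
Hence $X\lesssim e^{\varepsilon t/2}$ for $t$ sufficiently negative, uniformly in $h$. Letting $h\to0$ and using persistence of regularity on bounded time intervals, we obtain (i) for $n+1$. ∎

## 6. Proof of Theorem 1

Apply Theorem 2 to the Poisson kernel with parameter $r\in[1/2,1)$, for which $\hat\lambda_n=r^{|n|}$. By §3, at $T=0$,
$$\lambda_*=\frac{1-r^2}{1-2r\cos Y+r^2},\qquad v=\frac{-4r\sin Y}{1-2r\cos Y+r^2}.$$
Put
$$I_0=4\int_{-\pi}^\pi Y^2\lambda_*\,dY,\qquad I_1=-8\int_{-\pi}^\pi Y\lambda_*v\,dY.$$
Then $I_0\to0$ as $r\to1$. The function $-Y\lambda_*v$ is nonnegative, and it is comparable to $(1-r)^{-1}$ for $1-r\le Y\le2(1-r)$. Hence $I_1\ge c_1$ for an absolute constant $c_1>0$.

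Let $K=K(2)$ be the constant of Proposition 5, and put $K'=250\pi K$. Fix $r$ so that
$$I_0<c_1^2/(4K').\tag{23}$$

Now let $L\to\infty$. All estimates below are uniform over data with $\|u_0-u(0)\|_{H^1}\le1$.

Put $\ell=2\pi L$. By (i) and the conservation laws, $u$ has the mass $4\ell$ and the energy $-2\ell/3$ of $Q$. By (3), $u(0)$ is $O(L^{1/2})$ in $H^1$ and $O(1)$ in $L^\infty$. So the mass and energy of $u_0$ differ from those of $u$ by $O(L^{1/2})$. For large $L$ we have $E(u_0)<0$, and we may take $N=5\ell$ in Proposition 5. The smoothing length is then the constant $h=\nu/5$.

Let $\mathrm d=\mathrm{dist}(\cdot,2\pi\mathbb Z)$. By (3), uniformly in $\alpha\in\mathbb T_1^2$,
$$L^{-3}V_{L\alpha}(0)\longrightarrow8\pi\,\mathrm d(\alpha_1)^2+4\int_{\mathbb T_1}\mathrm d(Y-\alpha_2)^2\lambda_*(Y)\,dY.$$
The last integral is even in $\alpha_2$. Its derivative is
$$2\int_0^\pi Y\big(\lambda_*(\alpha_2-Y)-\lambda_*(\alpha_2+Y)\big)\,dY,$$
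which is positive for $0<\alpha_2<\pi$. So the limit has its only minimum at $\alpha=0$. Every minimizer $a$ of $V_a(0)$ therefore satisfies $a/L\to0$ modulo $2\pi$, and $L^{-3}V_a(0)\to I_0$.

Using (3) again, and $|\varphi'|\le\ell$,
$$V_a'(0)=2\,\mathrm{Im}\int\bar u_0\big(\varphi'(x-a_1)\partial_x+\varphi'(y-a_2)\partial_y\big)u_0=4\int_{\mathbb T_L}\varphi'(y-a_2)\,(\lambda_*v)(y/L)\,dy+O(L^{3/2}).$$
Since $L^{-1}\varphi'(LY-a_2)\to2Y$ for $|Y|<\pi$, dominated convergence gives $L^{-2}V_a'(0)\to-I_1$.

Finally, $KN^3/\ell^2=K'L$ and $\ell^2/N^2=1/25$. For bounded $\tau\ge0$, the polynomial of Proposition 5 satisfies
$$L^{-3}P(L\tau)\le I_0-c_1\tau+K'\tau^2+o(1).$$
By (23), for large $L$ the right side is negative on a fixed neighbourhood of $\tau_*=c_1/(2K')$. Proposition 5 shows that the solution with data $u_0$ blows up no later than $L\tau_*+1/25$. This proves (ii).

For the last assertion, take $t=-2L|\log\delta|-C_{n,L}$ with $C_{n,L}$ large. By (i), the datum $e^{-it}u(t)$ lies within $\delta/2$ of $Q$ in $H^n$. By phase invariance and continuous dependence, all sufficiently nearby data evolve in time $|t|$ to within $H^1$ distance $1$ of $e^{-it}u(0)$. They then blow up by (ii). ∎
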